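\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,latexsym,enumerate}
\def\Out{\operatorname{Out}}
\def\Hom{\operatorname{Hom}}
\def\Isom{\operatorname{Isom}}
\def\Diff{\operatorname{Diff}}
\def\Homeo{\operatorname{Homeo}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\E{\mathcal{E}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\newtheorem{example}{Example}[section]
\newtheorem{Def}[example]{Definition}
\newtheorem{prop}[example]{Proposition}
\newtheorem{Theo}[example]{Theorem}
\newtheorem{cor}[example]{Corollary}
\newenvironment{prf}{\noindent{\bf Proof}\ }{\hfill $\Box$\par\medskip}

\begin{document}

\title{\large\bf NON-CONNECTED COMPACT LIE GROUPS AS THE\\ FULL SYMMETRY GROUPS OF MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Closed manifolds will be smooth and connected, but not necessarily orientable. Let $X$ be a locally contractible topological group. Taylor~\cite{Ta} attached to $X$ a class $k_X\in H^3(\pi_0X,\pi_1X)$, which is zero precisely when the group structure passes to a universal covering of all the components at once. Brown and Mucuk~\cite{BM} showed that the pullbacks of this class govern the existence of all the simply connected covering groups of $X$.

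It is natural to ask which values the triple $(\pi_0X,\pi_1X,k_X)$ takes when $X$ consists of all the symmetries of a manifold. For a closed aspherical manifold $M$ with fundamental group $\pi$, the monoid $\E(M)$ of self homotopy equivalences has exactly these invariants. They are the group $\Out\pi$, the centre of $\pi$, and the Eilenberg--Mac Lane obstruction of the abstract kernel $\pi$. Raymond and Scott~\cite{RS} found manifolds for which this obstruction is non-zero, and so disproved the direct generalisation of Nielsen's realisation statement to higher dimensions. When the centre is trivial, every finite group occurs as $\Out\pi$, by theorems of Kojima~\cite{Ko} in dimension 3 and of Belolipetsky and Lubotzky~\cite{BL} in higher dimensions.

The aim of this paper is to prescribe all three invariants together. A triple with $\pi_0$ finite and $\pi_1$ free abelian of finite rank amounts to a compact Lie group $L$ whose identity component is a torus (Proposition 1.1). By work of Borel, Conner and Raymond (see \cite{CR,LR}), no other compact Lie group can act effectively on a closed aspherical manifold. Our main result, Theorem 4.1, is that {\em every} such $L$ acts freely on a closed aspherical manifold $M$ in such a way that $L\to\E(M)$ is a weak equivalence. It follows that a compact Lie group acts effectively on $M$ if and only if it embeds in $L$ (Corollary 4.2). It also follows that every class in $H^3(Q,A)$, for $Q$ finite and $A$ a lattice, is the obstruction of a closed aspherical manifold, and appears in Taylor's class for its diffeomorphism group (Corollary 4.3).

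The plan is as follows. We first reduce the theorem to the construction of a torus bundle over a sufficiently rigid base (Proposition 2.3). This base needs first Betti number zero together with a large second homology. We make it from a product of hyperbolic manifolds, whose first homology disappears on dividing by a finite group while its products survive.

The main input is the theorem of Bartel and Page~\cite{BP}, extending Cooper and Long~\cite{CL}, that every rational representation of a finite group is the first homology of a hyperbolic 3-manifold. We remove the unwanted isometries of these manifolds by Dehn surgery (Proposition 3.1). The use of surgery for this purpose is due to Kojima~\cite{Ko}, and closely related results were obtained by Kawauchi~\cite{Kw} and by Paoluzzi and Porti~\cite{PP}.

Section 5 treats arbitrary compact Lie groups. Bedford and Dadok~\cite{BD}, and Saerens and Zame~\cite{SZ}, realised these as automorphism groups of specially chosen geometric structures, and in particular each is the isometry group of some metric \cite{SZ}. We show that each is a maximal compact subgroup of the diffeomorphism group of a closed manifold, so that {\em every} invariant metric has exactly the given isometries (Theorem 5.1).

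The realisation problem is not solved here when $\pi_0$ is infinite. There is also one gap in the dimensions. For $\dim L\geq2$ we obtain every value of $\dim M-\dim L$ from 5 onwards and exclude those below 4 (Proposition 4.4), but we do not decide the value 4.

\section{Compact Lie groups and obstruction classes}

For a compact Lie group $L$ we write $L_0$ for the identity component and $Q=\pi_0L$. We call $L$ {\em toral} if $L_0$ is a torus, possibly trivial. In that case we write $T=L_0$ and $A=\pi_1T$. So $A$ is a {\em $Q$-lattice}, that is, a $Q$-module which is free abelian of finite rank.

The class $k_X$ is the obstruction class of the crossed module $\tilde X_0\to X$, where $\tilde X_0$ is the universal cover of the identity component \cite{BM}. It is also the first $k$-invariant of $BX$ \cite{BS}. The following description for toral groups is standard.

\begin{prop}
Let $Q$ be a finite group, $A$ a $Q$-lattice and $k\in H^3(Q,A)$. Then there is a toral group $L$ with $(\pi_0L,\pi_1L,k_L)=(Q,A,k)$. A morphism $\theta\colon\Phi\to Q$ from a finite group lifts to $L$ if and only if $\theta^*k=0$.
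\end{prop}

\begin{prf}
Put $\mathfrak t=A\otimes\mathbb R$ and $T=\mathfrak t/A$. A finite group has no higher cohomology with coefficients in $\mathfrak t$, so the connecting morphism
\[ \delta\colon H^2(\Phi,T)\to H^3(\Phi,A) \]
is an isomorphism, and likewise for $Q$. If $L$ is an extension of $T$ by $Q$, its crossed module is $\exp\colon\mathfrak t\to L$. The obstruction class is obtained by lifting a factor set of $L$ to $\mathfrak t$ and taking the coboundary. Up to a conventional sign this is $\delta$ of the class of the extension. Both assertions follow.
\end{prf}

We shall also use a theorem of Rezk~\cite{Re}: if $K$ is a compact Lie group and $L$ is toral, then every map $BK\to BL$ is homotopic to one induced by a continuous morphism $K\to L$.

\section{Aspherical manifolds and full actions}

Let $M$ be a closed aspherical manifold with fundamental group $\pi$. By Gottlieb~\cite{Go}, $\pi_0\E(M)=\Out\pi$, evaluation at a point identifies $\pi_1\E(M)$ with the centre of $\pi$, and the higher homotopy groups of $\E(M)$ vanish.

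We recall Borel's theorem, in the form given by Conner and Raymond (see \cite{CR} and \cite[Chapter 3]{LR}).

\begin{Theo}
Let a finite group $C$ act effectively on $M$ by homeomorphisms. In the group of all lifts of elements of $C$ to the universal cover, no non-trivial element of finite order centralises $\pi$. In particular, if $\pi$ has trivial centre, then $C\to\Out\pi$ is injective.
\end{Theo}

\begin{Def}{\em
An action of a toral group $L$ on $M$ is {\em full} if the resulting morphism of monoids $L\to\E(M)$ is a weak homotopy equivalence.}
\end{Def}

\begin{prop}
Let a toral group $L$ act smoothly and freely on a closed manifold $M$. Suppose that $N=M/T$ is aspherical, with fundamental group $\Pi$, and let $e\in H^2(\Pi,A)$ be the Euler class of the principal $T$-bundle $M\to N$. Suppose further that
\begin{enumerate}[(i)]
\item $\Pi$ has trivial centre and $H^1(\Pi,\QQ)=0$;
\item the action of $Q$ on $N$ induces an isomorphism $Q\to\Out\Pi$;
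\item the only automorphism of the group $A$ which fixes $e$ is the identity.
\end{enumerate}
Then $M$ is aspherical and the action is full.
\end{prop}

\begin{prf}
The homotopy sequence of the bundle shows that $M$ is aspherical and that $\pi$ is the central extension of $A$ by $\Pi$ with class $e$. By (i) the centre of $\pi$ is $A$. So $L\to\E(M)$ is an isomorphism on $\pi_1$, and every automorphism $\alpha$ of $\pi$ induces automorphisms of $A$ and of $\Pi$.

Suppose that $\alpha$ induces the identity on $\Pi$. Its restriction to $A$ then fixes $e$, and so is the identity by (iii). Hence $x\mapsto x^{-1}\alpha(x)$ defines a morphism $\Pi\to A$. This is zero by (i), so $\alpha$ is the identity.

It follows that $\Out\pi\to\Out\Pi$ is injective. Since the composite $Q\to\Out\pi\to\Out\Pi$ is an isomorphism, so is $Q\to\Out\pi$.
\end{prf}

A full action determines which other groups can act.

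\begin{prop}
Suppose given a full action of a toral group $L$ on $M$.
\begin{enumerate}[(i)]
\item Every compact Lie group which acts continuously and effectively on $M$ is isomorphic to a closed subgroup of $L$.
\item A morphism $\theta\colon\Phi\to Q=\Out\pi$ from a finite group is induced by an action of $\Phi$ on $M$ if and only if $\theta^*k_L=0$.
\end{enumerate}
\end{prop}

\begin{prf}
An action of $K$ gives a map $BK\to B\E(M)\simeq BL$, which by Rezk's theorem comes from a morphism $\phi\colon K\to L$. If $\phi$ is not injective, its kernel contains a subgroup $C$ of prime order. Then $BC\to B\E(M)$ is null-homotopic, so the fibration $M\times_CEC\to BC$ is fibre homotopy trivial. The fundamental group of its total space is the group of lifts of elements of $C$, which is therefore $\pi\times C$. For an effective action this contradicts Theorem 2.1, and (i) follows.

If $\theta$ is induced by an action, then $B\theta$ lifts to $BL$, and so $\theta^*k_L=0$. Conversely, if this class vanishes, then $\theta$ lifts to $L$ by Proposition 1.1.
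\end{prf}

\section{Hyperbolic manifolds and their products}

We need three published results.

\begin{enumerate}[(a)]
\item For a finite group $G$ and a finite dimensional $\QQ G$-module $W$, there is a closed orientable hyperbolic 3-manifold with a free orientation preserving action of $G$ whose first rational homology is isomorphic to $W$ (Bartel and Page~\cite{BP}).
\item Every loop in a closed orientable 3-manifold is freely homotopic to a knot whose complement is hyperbolic of finite volume (Myers~\cite{My}).
\item If a non-elementary subgroup of a hyperbolic group $\Lambda$ normalises no non-trivial finite subgroup of $\Lambda$, then it contains an element $\gamma$ of infinite order whose maximal elementary subgroup in $\Lambda$ is $\langle\gamma\rangle$ (Ol'shanskii~\cite{Ol}; see also Hull~\cite{Hu}).
\end{enumerate}

We also use Mostow--Prasad rigidity, Thurston's hyperbolic Dehn surgery theorem, and the fact that a closed 3-manifold with a hyperbolic finite cover is hyperbolic. Isometry groups include the orientation reversing isometries.

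\begin{prop}
Let $G$ be a finite group, $H$ a normal subgroup and $W$ a finite dimensional $\QQ G$-module. Then there is a closed orientable hyperbolic $3$-manifold $Y$ with a free isometric action of $G$ such that
\[ H_1(Y,\QQ)\cong W\quad\text{and}\quad\Isom(Y/H)=G/H. \]
Further, infinitely many non-isometric manifolds $Y/H$ occur.
\end{prop}

\begin{prf}
Start with a manifold $Y'$ given by (a), with hyperbolic structure lifted from $X=Y'/G$. Let $\Gamma\subseteq\Gamma_1$ be the fundamental groups of $Y'$ and $Y'/H$, and let $\Lambda$ be the normaliser of $\Gamma_1$ in $\Isom\HH^3$. Then $\Lambda$ is a cocompact lattice and $\Lambda/\Gamma_1=\Out\Gamma_1$.

The limit set of $[\Gamma,\Gamma]$ is the whole sphere, so this group preserves no proper totally geodesic subspace. Hence it normalises no non-trivial finite subgroup. By (c) there is $\gamma\in[\Gamma,\Gamma]$ such that
\[ g\in\Lambda,\quad g\gamma g^{-1}=\gamma^{\pm1}\quad\Longrightarrow\quad g\in\langle\gamma\rangle. \tag{$\star$} \]
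By (b) there is a knot $\kappa$ in $X$ which represents $\gamma$ and has hyperbolic complement. Choose a meridian $\mu$ and a longitude $\lambda$, and let $X_n$ be the result of surgery on $\kappa$ with slope $\mu+n\lambda$. Both $\mu$ and $\lambda$ have trivial image in $G$. So the covering of the exterior of $\kappa$ extends to a connected $G$-covering $Y_n\to X_n$. We show that $Y_n$ has the required properties for large $n$.

The manifold $Y_n$ is obtained from $Y'$ by surgery on the $|G|$ lifts of $\kappa$. Let $E$ be their exterior, and let $U\subseteq H_1(E,\QQ)$ be spanned by their meridians $\mu_i$. Then $H_1(E,\QQ)/U\cong W$ as $\QQ G$-modules. Each lift is null-homologous in $Y'$, so the longitudes can be written $\lambda_i=\sum_j a_{ij}\mu_j$. The matrix $1+n(a_{ij})$ is invertible for large $n$, and then the classes $\mu_i+n\lambda_i$ span $U$. Hence $H_1(Y_n,\QQ)\cong W$.

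For large $n$, the manifold $X_n$ is hyperbolic and the core of the surgery is a geodesic. Its length tends to zero, while the lengths of the other primitive closed geodesics are bounded below. This gives the last assertion of the proposition. It also shows that the finite group $I=\Isom(Y_n/H)$ preserves the union of the lifted cores. So $I$ acts on the complement $E_1$ of small tubes about these, and acts by Euclidean isometries on its boundary tori. The subgroup $G/H$ permutes these tori simply transitively.

As a manifold, $E_1=E/H$ is independent of $n$, and its interior is hyperbolic of finite volume. So its self-homeomorphisms induce only finitely many isomorphisms between the first homology groups of boundary tori. Write these as matrices with respect to the lifts of $\mu,\lambda$. A matrix coming from $I$ has $(1,n)$ as an eigenvector. A non-scalar matrix has at most two eigenlines, so for large $n$ all the matrices coming from $I$ are $\pm1$.

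Thus $I$ preserves the foliation of $\partial E_1$ by closed Euclidean geodesics of slope $\mu$. On coning off each of these, we obtain an effective action of $I$ on $Y'/H$ which preserves the preimage of $\kappa$. Let $i\in I$. After composing with an element of $G/H$, we may suppose that $i$ preserves the component representing $\gamma\in\Gamma_1$. The class of $i$ in $\Out\Gamma_1$ is then represented by an element of $\Lambda$ conjugating $\gamma$ to $\gamma^{\pm1}$. By $(\star)$ this class is trivial, and Theorem 2.1 gives $i=1$. Hence $I=G/H$.
\end{prf}

We next collect the other factors of our products.

\begin{Def}{\em
A {\em rigid factor} of dimension $n\geq2$ is a cocompact lattice $\Delta$ in $\Isom\HH^n$ together with a finite quotient $J=\Delta/\Delta'$, such that $\Out\Delta=1$, $H^1(\Delta,\QQ)=0$, the centre of $J$ is trivial, $\Delta'$ is torsion-free, and $H^1(\Delta',\QQ)\neq0$.}
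\end{Def}

\begin{prop}
In each of the dimensions $2$ and $3$ there are rigid factors with infinitely many non-isomorphic groups $\Delta$.
\end{prop}

\begin{prf}
In dimension 3, apply Proposition 3.1 with $G=H$ the symmetric group on three letters and $W$ its sign representation. Take $\Delta=\pi_1(Y/G)$ and $J=G$.

In dimension 2, let $q\geq7$ be prime, and let $\Delta$ be generated by the reflections in the sides of a triangle with angles $\pi/2,\pi/3,\pi/q$. Its abelianisation is finite. Every automorphism of $\Delta$ is induced by a homeomorphism of the plane (Macbeath~\cite{Mb}), and this permutes the triangles of the tessellation. After composition with an element of $\Delta$ it preserves the original triangle. It then preserves each side, since the three vertex groups have different orders. Hence $\Out\Delta=1$.

The matrices
\[ \begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad \begin{pmatrix}-1&1\\0&1\end{pmatrix} \]
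define involutions in $PGL_2(\mathbb F_q)$ whose products in pairs have orders $2$, $3$ and $q$. They give a morphism from $\Delta$ which is injective on the vertex groups. Its kernel is therefore the group of a closed hyperbolic surface, and has positive first Betti number. Its image $J$ contains $PSL_2(\mathbb F_q)$, and so has trivial centre.
\end{prf}

\begin{prop}
Let $\Delta_0,\ldots,\Delta_r$ be pairwise non-isomorphic cocompact lattices in the isometry groups of hyperbolic spaces of dimensions at least $2$. Let $\Pi$ be a subgroup of finite index in their product which projects onto each factor. Then $\Pi$ has trivial centraliser in the product of the isometry groups, and every automorphism of $\Pi$ is the restriction of a product of automorphisms of the $\Delta_i$.
\end{prop}

\begin{prf}
A non-trivial normal subgroup of $\Delta_i$ has the whole sphere as limit set, and so has trivial centraliser in the isometry group. This gives the first assertion.

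Let $K_i$ be the kernel of $\Pi\to\Delta_i$. The centraliser in $\Pi$ of a normal subgroup $U$ is the intersection of those $K_i$ for which $U$ has non-trivial image in $\Delta_i$. In particular, $K_i$ is the centraliser of $\Pi\cap\Delta_i$. So the $K_i$ are the maximal members of the set of centralisers of non-trivial normal subgroups, and every automorphism permutes them. The quotients $\Pi/K_i=\Delta_i$ are pairwise non-isomorphic, so each $K_i$ is preserved. The second assertion follows.
\end{prf}

\section{Realisation by aspherical manifolds}

We can now prove the main result.

\begin{Theo}
Let $L$ be a compact Lie group whose identity component is a torus, and let $d\geq5$. Then there is a closed aspherical manifold $M$ of dimension $\dim L+d$ with a free smooth action of $L$ such that
\[ L\to\E(M) \]
is a weak homotopy equivalence. If $\dim L\leq1$, one may also take $d=3$.
\end{Theo}

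\begin{prf}
Let $m\geq3$ be a multiple of $|Q|$, and let $D$ be the $m$-torsion subgroup of $T$. The class of $L$ in $H^2(Q,T)$ is killed by $m$, and so comes from $H^2(Q,D)$. Hence $L$ has a finite subgroup $F$ with $F\cap T=D$ and $F/D=Q$.

Suppose first that $d\geq5$. By Proposition 3.3 there are rigid factors $\Delta_i\to J_i$, for $1\leq i\leq r$, with the $\Delta_i$ pairwise non-isomorphic and with dimensions adding up to $d-3$. Let $C_i$ be the closed hyperbolic manifold with group $\Delta_i'$, and put
\[ C=C_1\times\cdots\times C_r,\qquad J=J_1\times\cdots\times J_r,\qquad V=H^1(C,\QQ). \]
Then $J$ acts on $C$ and has trivial centre. Also $V\neq0$, while $V^J=0$.

Apply Proposition 3.1 with
\[ G=F\times J,\qquad H=D\times J,\qquad W=A\otimes V, \]
where $F$ acts on $A$ through $Q$. We choose the resulting manifold $Y$ so that $\Delta_0=\pi_1(Y/H)$ is isomorphic to none of $\Delta_1,\ldots,\Delta_r$. The group $G$ acts diagonally on $Y\times C$, and the action is free because it is free on $Y$. So we have closed aspherical $d$-manifolds
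\[ N=(Y\times C)/H,\qquad B=(Y\times C)/G=N/Q. \]

We next construct a principal $L$-bundle over $B$. The K\"unneth projection and evaluation give a $G$-equivariant surjection
\[ H_2(Y\times C,\QQ)\to H_1(Y,\QQ)\otimes H_1(C,\QQ)=A\otimes V\otimes V^*\to A\otimes\QQ . \]
This is a $G$-invariant class in $H^2(Y\times C,A\otimes\QQ)$. So some non-zero multiple of it comes from a class $e_0\in H^2(B,\underline A)$, where $\underline A$ is the local system determined by $A$.

Let $\underline T$ be the sheaf of smooth sections of the corresponding bundle of tori over $B$. The exponential sequence gives $H^1(B,\underline T)\cong H^2(B,\underline A)$. Thus $e_0$ determines a principal $(T\rtimes G)$-bundle $R\to B$ with $R/T=Y\times C$, and the Euler class of $R\to Y\times C$ is the pullback of $e_0$. There is a surjective morphism
\[ T\rtimes(F\times J)\to L,\qquad (t,f,j)\mapsto tf, \]
with finite kernel. Let $M$ be the quotient of $R$ by this kernel. Then $L$ acts freely on $M$, the quotient $M/T$ is $N$, and the pullback of $M\to N$ to $Y\times C$ is $R$.

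It remains to check the three conditions of Proposition 2.3. The Euler class $e$ of $M\to N$ maps $H_2(N,\QQ)$ onto $A\otimes\QQ$, since its pullback has the corresponding property. This gives (iii).

The group $\Pi=\pi_1N$ is the fibre product
\[ \Pi=\Delta_0\times_J(\Delta_1\times\cdots\times\Delta_r). \]
So Proposition 3.4 applies, and $\Pi$ has trivial centre. Also
\[ H^1(N,\QQ)=(W^*\oplus V)^H=0, \]
because $J$ has no non-zero invariants in $V$ or in $W^*$. This gives (i).

For (ii), put $\hat\Delta_0=\pi_1(Y/G)$, so that $\pi_1B=\hat\Delta_0\times_J(\Delta_1\times\cdots\times\Delta_r)$. The centraliser of $\Pi$ in $\pi_1B$ is trivial, and so $Q\to\Out\Pi$ is injective.

Let $\alpha$ be an automorphism of $\Pi$. By Proposition 3.4 it has the form $(\alpha_0,\ldots,\alpha_r)$. The automorphisms $\alpha_1,\ldots,\alpha_r$ are inner, and $\Pi$ projects onto $\Delta_1\times\cdots\times\Delta_r$. So after changing $\alpha$ by an inner automorphism we may suppose that they are all the identity. By Mostow rigidity and the choice of $Y$, the automorphism $\alpha_0$ is conjugation by an element $g$ of $\hat\Delta_0$.

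Since $\alpha$ preserves the fibre product, $\alpha_0$ induces the identity on the quotient $J$ of $\Delta_0$. Hence the image of $g$ in $J$ is central, and so trivial. Thus $(g,1,\ldots,1)$ lies in $\pi_1B$, and $\alpha$ is conjugation by this element. This proves (ii), and the theorem for $d\geq5$.

Finally let $d=3$ and $\dim L\leq1$. We use the same construction with $C$ a point, $J=1$, $W=0$ and $e_0=0$. Conditions (i) and (ii) hold directly by Proposition 3.1 and Mostow rigidity. Condition (iii) is empty if $A=0$. If $A=\ZZ$, then $M\to N$ is a flat circle bundle with holonomy group $D$. Since $H^1(\Pi,\mathbb R)=0$, the connecting morphism $H^1(\Pi,T)\to H^2(\Pi,\ZZ)$ is injective. So $e$ has order $m\geq3$, and $-e\neq e$, as required.
\end{prf}

\begin{cor}
For every toral group $L$ there is a closed aspherical manifold $M$ such that a compact Lie group acts continuously and effectively on $M$ if and only if it is isomorphic to a closed subgroup of $L$.
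\end{cor}

\begin{prf}
Combine Theorem 4.1 with Proposition 2.4(i).
\end{prf}

For finite $L$ this is the known consequence of Kojima's theorem \cite{Ko}. We now return to covering groups.

\begin{cor}
Let $Q$ be a finite group, $A$ a $Q$-lattice and $k\in H^3(Q,A)$. Then there is a closed aspherical manifold $M$, with fundamental group $\pi$, having the following properties.
\begin{enumerate}[(i)]
\item $\Out\pi=Q$, the centre of $\pi$ is the $Q$-module $A$, and the first $k$-invariant of $B\E(M)$ is $k$.
\item A subgroup of $Q$ is realised by a group of diffeomorphisms, or of homeomorphisms, of $M$ if and only if $k$ restricts to zero on it.
\item Let $X$ be $\Diff(M)$ or $\Homeo(M)$. Then $Q$ is a retract of $\pi_0X$, the $Q$-module $A$ is a retract of $\pi_1X$, and restriction followed by the coefficient morphism takes $k_X$ to $k$.
\end{enumerate}
In particular, if $k\neq0$, then the group structure of $X$ does not lift to a universal covering which is bijective on components.
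\end{cor}

\begin{prf}
Choose $L$ by Proposition 1.1 and $M$ by Theorem 4.1. Then (i) is immediate, and (ii) follows from Proposition 2.4(ii), whose proof gives a smooth action. The composite $BL\to BX\to B\E(M)$ is a weak equivalence, so (iii) follows from the naturality of the first $k$-invariant. The last statement is then Taylor's theorem \cite[Corollary 5.5]{BM}.
\end{prf}

The dimensions in Theorem 4.1 are within one of the best possible.

\begin{prop}
If a toral group $L$ with $\dim L\geq2$ has a free smooth full action on a closed aspherical manifold $M$, then $\dim M\geq\dim L+4$.
\end{prop}

\begin{prf}
The morphism $A\to\pi$ is injective, so $N=M/T$ is aspherical, with group $\Pi=\pi/A$. Suppose that $\dim N\leq3$, and write $b_i$ for its Betti numbers. We show that $\Out\pi$ is infinite, which is a contradiction.

If $b_2=0$, then $H^2(\Pi,A)=H^2(\Pi,\ZZ)\otimes A$ is finite. So a congruence subgroup of $GL(A)$ fixes the Euler class, and its elements extend to automorphisms of $\pi$. These are distinct in $\Out\pi$, since inner automorphisms fix $A$.

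If $b_2>0$, then $b_1>0$. This is clear for aspherical surfaces, and follows from $\chi(N)=0$ in dimension 3. The group $\Hom(\Pi,A)$ has rank at least $2b_1$ and acts faithfully on $\pi$. Its elements which act by inner automorphisms form a quotient of the centre of $\Pi$. This centre is finitely generated. If its rank exceeds 1, then $\Pi$ is virtually abelian (see \cite[Chapter 11]{He}), and a transfer argument embeds the centre in $H_1(\Pi,\QQ)$. In every case its rank is at most $b_1$, and so $\Out\pi$ is again infinite.
\end{prf}

\section{General compact Lie groups}

A group which is not toral cannot act effectively on a closed aspherical manifold. It can still be made maximal among the compact groups acting on some other manifold. The use of connected sums to destroy symmetry goes back to Bloomberg~\cite{Bl}, and that of invariant maps to manifolds of non-positive curvature to Schoen and Yau~\cite{SY}.

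\begin{Theo}
Every compact Lie group $L$ acts smoothly and freely on a closed manifold $M$ in such a way that $L$ is a maximal compact subgroup of $\Diff(M)$. In particular, every $L$-invariant Riemannian metric on $M$ has isometry group exactly $L$.
\end{Theo}

\begin{prf}
Let $\ell=\dim L$. Embed $L$ in an orthogonal group, and take the product of a suitable Stiefel manifold with a sphere. This gives a closed $(\ell+1)$-connected manifold $P$ with a free action of $L$, such that $d=\dim P-\ell$ is a multiple of 3 and is at least $\ell+3$.

By Proposition 3.1 with $G=1$, there are $d/3$ pairwise non-isometric closed orientable hyperbolic 3-manifolds with trivial isometry group. Let $Z$ be their product and $\Gamma=\pi_1Z$. By Proposition 3.4, $\Gamma$ has trivial centre and $\Out\Gamma=1$.

Remove from $P$ an invariant tube $L\times D^d$ about an orbit, and replace it by $L\times(Z\setminus\operatorname{int}D^d)$. The result is a closed manifold $M$ with a free action of $L$. The complement of the tube in $P$ is $(\ell+1)$-connected, so an orbit map $L_0\to M$ is null-homotopic.

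The quotient $N=M/L_0$ is the connected sum of the simply connected manifold $P/L_0$ with $|Q|$ copies of $Z$, and is orientable. So $\pi_1M=\pi_1N$ is a free product of copies of $\Gamma$. Let $\rho\colon\pi_1M\to\Gamma$ be the projection onto the first of these. It is induced by a map $N\to Z$ of degree $\pm1$.

Now let $K\supseteq L$ be a compact subgroup of $\Diff(M)$. It preserves a Riemannian metric, and so is a Lie group acting smoothly. The group $\Gamma$ is freely indecomposable and not cyclic, so by the Kurosh theorem $K$ permutes the conjugacy classes of the free factors. Let $K'$ be the stabiliser of the first. Since $Q$ permutes the classes simply transitively, we have $K=LK'$ and $L\cap K'=L_0$. We must show that $K'=L_0$.

Let $\hat M\to M$ be the $\Gamma$-covering defined by $\rho$. Each element of $K'$ preserves the kernel of $\rho$, and so lifts to $\hat M$. As $\Gamma$ has trivial centre and only inner automorphisms, exactly one lift commutes with $\Gamma$. These lifts define a smooth action of $K'$ on $\hat M$.

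Choose a smooth $\Gamma$-equivariant map $h$ from $\hat M$ to the universal cover of $Z$. The target has non-positive curvature, so we may send $x$ to the centre of mass of the points $h(kx)$, $k\in K'$, with respect to Haar measure \cite{Ka}. This gives a smooth $K'$-invariant map $M\to Z$ inducing $\rho$. It descends to a map $f\colon N\to Z$, which has degree $\pm1$ because $Z$ is aspherical.

The preimage in $M$ of a regular value of $f$ is a finite union of $L_0$-orbits, and is invariant under $K_0$. So the orbits of $K_0$ have dimension $\ell$ on a non-empty open set. Principal orbits are dense and of maximal dimension, so every $K_0$-orbit has dimension at most $\ell$. Each therefore coincides with an $L_0$-orbit. It follows that $K'$ acts on $N$, through a finite group $\bar K$ acting effectively and preserving $f$.

Since $f$ has non-zero degree, $\bar K$ preserves orientation. The preimage of a generic regular value is a union of free $\bar K$-orbits, on each of which the local degree is constant. Hence $|\bar K|$ divides the degree of $f$, and $\bar K=1$.

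Thus $K'$ preserves every $L_0$-orbit. If $S_x\subseteq K'$ is the stabiliser of $x\in M$, then multiplication $L_0\times S_x\to K'$ is a homeomorphism. So all the $S_x$ have the same dimension and the same number of components. By the slice theorem and the connectedness of $M$, they are all conjugate to one subgroup $S=S_{x_0}$. Their conjugacy class is $L_0/U$, where $U$ is the normaliser of $S$ in $L_0$, and $x\mapsto S_x$ is a continuous $L_0$-equivariant map
\[ M\to L_0/U . \]
Its composite with the orbit map at $x_0$ is the projection $L_0\to L_0/U$, which is therefore null-homotopic. On lifting a null-homotopy, we deform the identity of $L_0$ to a map into a single coset of $U$. A map of degree one is surjective, so $U=L_0$. Hence all the stabilisers are equal to $S$. As the action is effective, $S=1$, and so $K'=L_0$.
\end{prf}

\begin{example}{\em
Taylor~\cite{Ta} considered the three extensions of the circle by $\ZZ/2$: the product, the group $O(2)$, and the normaliser of a circle in the unit quaternions. By Theorem 4.1 with $d=3$, each has a free full action on a closed aspherical 4-manifold. In the third case every element outside the circle has order 4. So the only non-trivial homotopy class of self-equivalences of this manifold has order 2 and contains a diffeomorphism of order 4, but contains no involution. Neither its diffeomorphism group nor its homeomorphism group has a universal covering group with the same components.

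For an arbitrary finite group $Q$, take an exact sequence
\[ 0\to A\to P_2\to P_1\to P_0\to\ZZ\to0 \]
with the $P_i$ finitely generated free $\ZZ Q$-modules, and let $k\in H^3(Q,A)$ be its class. The restriction of $k$ to a subgroup $Q'$ generates $H^3(Q',A)\cong\ZZ/|Q'|$. So Corollary 4.3 gives a closed aspherical manifold with outer automorphism group exactly $Q$, no non-trivial subgroup of which is realised by homeomorphisms.}
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{BP} A. Bartel and A. Page, Group representations in the homology of 3-manifolds, {\em Comment. Math. Helv.} 94 (2019); arXiv:1605.04866.
\bibitem{BD} E. Bedford and J. Dadok, Bounded domains with prescribed group of automorphisms, {\em Comment. Math. Helv.} 62 (1987).
\bibitem{BL} M. Belolipetsky and A. Lubotzky, Finite groups and hyperbolic manifolds, {\em Invent. Math.} 162 (2005).
\bibitem{Bl} E.M. Bloomberg, Manifolds with no periodic homeomorphisms, {\em Trans. Amer. Math. Soc.} 202 (1975).
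\bibitem{BM} R. Brown and O. Mucuk, Covering groups of non-connected topological groups revisited, {\em Math. Proc. Camb. Phil. Soc.} 115 (1994).
\bibitem{BS} R. Brown and C.B. Spencer, $\mathcal G$-groupoids, crossed modules and the fundamental groupoid of a topological group, {\em Proc. Kon. Ned. Akad. Wet.} 79 (1976).
\bibitem{CR} P.E. Conner and F. Raymond, Manifolds with few periodic homeomorphisms, in Lecture Notes in Math. 299, Springer (1972).
\bibitem{CL} D. Cooper and D.D. Long, Free actions of finite groups on rational homology 3-spheres, {\em Topology Appl.} 101 (2000).
\bibitem{Go} D.H. Gottlieb, A certain subgroup of the fundamental group, {\em Amer. J. Math.} 87 (1965).
\bibitem{He} J. Hempel, {\em 3-manifolds}, Ann. of Math. Studies 86, Princeton (1976).
\bibitem{Hu} M. Hull, Small cancellation in acylindrically hyperbolic groups, {\em Groups Geom. Dyn.} 10 (2016).
\bibitem{Ka} H. Karcher, Riemannian center of mass and mollifier smoothing, {\em Comm. Pure Appl. Math.} 30 (1977).
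\bibitem{Kw} A. Kawauchi, Almost identical imitations of (3,1)-dimensional manifold pairs and the branched coverings, {\em Osaka J. Math.} 29 (1992).
\bibitem{Ko} S. Kojima, Isometry transformations of hyperbolic 3-manifolds, {\em Topology Appl.} 29 (1988).
\bibitem{LR} K.B. Lee and F. Raymond, {\em Seifert fiberings}, Amer. Math. Soc. (2010).
\bibitem{Mb} A.M. Macbeath, The classification of non-euclidean plane crystallographic groups, {\em Canad. J. Math.} 19 (1967).
\bibitem{My} R. Myers, Excellent 1-manifolds in compact 3-manifolds, {\em Topology Appl.} 49 (1993).
\bibitem{Ol} A.Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, {\em Internat. J. Algebra Comput.} 3 (1993).
\bibitem{PP} L. Paoluzzi and J. Porti, Hyperbolic isometries versus symmetries of links, {\em Topology Appl.} 156 (2009); arXiv:math/0603219.
\bibitem{RS} F. Raymond and L.L. Scott, Failure of Nielsen's theorem in higher dimensions, {\em Arch. Math.} 29 (1977).
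\bibitem{Re} C. Rezk, Classifying spaces for 1-truncated compact Lie groups, {\em Algebr. Geom. Topol.} 18 (2018).
\bibitem{SZ} R. Saerens and W.R. Zame, The isometry groups of manifolds and the automorphism groups of domains, {\em Trans. Amer. Math. Soc.} 301 (1987).
\bibitem{SY} R. Schoen and S.-T. Yau, Compact group actions and the topology of manifolds with non-positive curvature, {\em Topology} 18 (1979).
\bibitem{Ta} R.L. Taylor, Covering groups of nonconnected topological groups, {\em Proc. Amer. Math. Soc.} 5 (1954).
\end{thebibliography}

\end{document}
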